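\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\title[Bisector incidences and pinned distance sets]{Bisector Incidences and Pinned Distance Sets in Dimensions Three and Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove lower bounds on the number of perpendicular bisectors that pass through two pins, and apply them to Falconer's pinned distance problem. Let $d=3$ or $d=4$, and let $E\subset\R^d$ be a Borel set with $\dim_H(E)>d/2$. We find a point $x\in E$ whose pinned distance set satisfies
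\[
\dim_H(\Delta_x(E))\ge 11/14\quad(d=3),\qquad \dim_H(\Delta_x(E))\ge 6/7\quad(d=4).
\]
In both dimensions the previous bound, due to Cs\"ornyei and Stull, was $2/3$.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the size of the pinned distance sets
\[
\Delta_x(E):=\{|x-y| : y\in E\}
\]
of a Borel set $E\subset\R^d$ with $\dim_H(E)>d/2$. Falconer's conjecture \cite{Fal} asserts that the set of all distances in such a set has positive Lebesgue measure. It was recently proved in \cite{OAI}; see also \cite{BIY,ILLLR}. The pinned conjecture asks for the same conclusion for a single set $\Delta_x(E)$ with $x\in E$, and it does not follow from the unpinned statement. Its dimensional form predicts that
\begin{equation}\label{eq:target}
\sup_{x\in E}\dim_H(\Delta_x(E))
\end{equation}
is equal to $1$.

Shmerkin and Wang \cite{SW} confirmed this prediction when the Hausdorff and packing dimensions of $E$ agree. For arbitrary planar sets, Stull \cite{Stu} bounded \eqref{eq:target} from below by $3/4$, and Iosevich and Yavicoli \cite{IY} raised this to $0.7813\ldots$. For $d\ge3$, Du, Ou, Ren and Zhang \cite{DORZ} obtained $\frac{d+2}{2d+2}$, which is $5/8$ in $\R^3$ and $3/5$ in $\R^4$. The strongest earlier result in these two dimensions is the following.

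\begin{theorem}[Cs\"ornyei and Stull \cite{CS}]
If $d\in\{3,4\}$ and $E\subset\R^d$ is a Borel set with $\dim_H(E)>d/2$, then \eqref{eq:target} is at least $2/3$.
\end{theorem}

We improve both cases under the same hypotheses.

\begin{theorem}\label{thm:main}
Let $d\in\{3,4\}$ and let $E\subset\R^d$ be a Borel set with $\dim_H(E)>d/2$. Then there is a point $x\in E$ such that
\[
\dim_H(\Delta_x(E))\ge\gamma_d,\qquad\text{where }\ \gamma_3=\frac{11}{14},\quad \gamma_4=\frac67 .
\]
\end{theorem}

The argument of \cite{CS} replaces spheres by their tangent hyperplanes. Ours uses the curvature of the spheres, and it works with two pins $x,x'$ at once. If both pins determine few distances, then many pairs of points of $E$ are equidistant from $x$ and also from $x'$. Their perpendicular bisectors contain the line $xx'$. The reflections in the bisectors of a closed polygon compose to an isometry that fixes a vertex. For a triangle this isometry is a reflection, which reveals one coordinate of the vertex. In $\R^4$, for a quadrilateral that is not inscribed in a circle, it is a nontrivial rotation, which reveals two. There must therefore be many different bisectors, and the incidence theorem of Ren and Wang \cite{RW} turns this into a lower bound for the number of distances.

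In $\R^3$, two unrelated pins cannot give more than $3/4$, because two distances may already determine a point of $E$. We get past this by choosing $x'$ close to $x$, so that the two distances have their leading digits in common.

\medskip
Several ingredients come from earlier work. The triangle argument is a form of the observation of Solymosi and T\'oth \cite{ST} that three angles are determined by their pairwise sums, which Katz and Tardos \cite{KT} developed in terms of entropy. Iosevich and Yavicoli \cite{IY} combined the Katz--Tardos estimate with \cite{RW} in the plane, and their work is the closest to ours in method. Studying a competing point at the same distance through its bisector is the approach of Stull \cite{Stu}. Choosing scales by means of a Lipschitz function follows \cite{KS,Stu,CS}. The new ingredients are the two-pin bisector estimates, including the one for quadrilaterals, the use of nearby pins, and the particular selection of scales.

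\medskip
Section \ref{sec:prelim} sets up the notion of complexity that we use and reduces Theorem \ref{thm:main} to a statement about one pair of points. Section \ref{sec:proj} contains projection and slicing lemmas, and Section \ref{sec:bis} the bisector estimates. In Section \ref{sec:lip} we prove two lemmas on Lipschitz functions, and in Section \ref{sec:dist} we complete the proof.

We do not reach the conjectured value $1$. As in \cite{CS}, the restriction to $d\le4$ comes from the inequality $d/2\ge d-2$, which we need in Lemma \ref{lem:pin}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $t_+=\max\{t,0\}$.

\subsection{Discretized incidences}
A nonempty finite family of dyadic $\delta$-cubes is a \emph{$(\delta,\alpha,c)$-set} if each dyadic cube of side $\rho\in[\delta,1]$ contains at most a proportion $c\rho^\alpha$ of the family. A \emph{$\delta$-hyperplane} is the set of hyperplanes dual to the points of a dyadic $\delta$-cube, and we apply the same terminology to families of $\delta$-hyperplanes by duality. The next theorem is \cite[Theorem 4.1]{RW} for $m=2$ and \cite[Theorem 1.1]{CS} in general.

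\begin{theorem}\label{thm:RW}
Let $m\ge2$, $\kappa\in(m-2,m-1]$, $\alpha\in(0,m]$ and $\eps>0$. There is an $\eta>0$ with the following property for all small $\delta$ and all $M$. Let $\mathcal P$ be a $(\delta,\alpha,\delta^{-\eta})$-set of cubes in $[0,1]^m$. For each $Q\in\mathcal P$, let $\mathcal H(Q)$ be a $(\delta,\kappa,\delta^{-\eta})$-set of $\sim M$ many $\delta$-hyperplanes meeting $Q$. Then
\[
\Big|\bigcup_{Q\in\mathcal P}\mathcal H(Q)\Big|\gtrsim_\eps \delta^{-\min\{\alpha,\frac{\alpha+\kappa-(m-2)}2,1\}+\eps}M .
\]
\end{theorem}

\subsection{Basic properties of complexity}
In place of Kolmogorov complexity we use Hrushovski's coarse pseudofinite dimension \cite{Hru}; see also \cite[Section 2]{BB}. It obeys the same rules, with no error terms.

Fix a nonprincipal ultrafilter on $\N$. Limits in $n$, and the notation $o(n)$, refer to this ultrafilter. An \emph{object} is an element of the corresponding ultrapower of $(\N,+,\cdot)$. Thus it is a sequence, indexed by $n$, of finite data coded by integers, such as points with real algebraic coordinates, finite sets, or rational weights. We fix an object $A$, which includes $n$ and plays the role of an oracle. For a countable collection $C$ of objects, a set $Z=(Z_n)$ is \emph{definable over $C$} if it is given by a first-order formula with parameters from $C$ and $A$. The \emph{complexity} of an object $u$ and the \emph{mutual information} are
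\begin{align*}
K(u\mid C)&=\inf\Big\{\lim\frac{\log|Z_n|}{n} : u\in Z,\ Z\text{ definable over }C\Big\},\\
I(u;v\mid C)&=K(u\mid C)-K(u\mid C,v).
\end{align*}
All complexities below are finite. We call $u$ and $v$ \emph{independent over $C$} if $I(u;v\mid C)=0$. A \emph{copy of $u$ over $C$} is an object lying in the same sets definable over $C$ as $u$. Replacing $u$ by a copy changes no complexity that involves only $u$ and $C$. We use three standard facts.

\begin{itemize}
\item[(K1)] $K(u,v\mid C)=K(u\mid C)+K(v\mid C,u)$.
\item[(K2)] Every $u$ has a copy over $C$ that is independent of $u$ over $C$.
\item[(K3)] There are copies $u^0,u^1,\dots$ of $u$ over $C$, each independent over $C$ of the tuple of its predecessors, such that any two increasing subtuples of equal length are copies of each other over $C$.
\end{itemize}
Fact (K1) is proved by counting fibres, since cardinality is definable. For (K2), a definable set containing $u$ cannot be covered by finitely many sets of exponent less than $K(u\mid C)$, and the ultrapower is countably saturated. Iterating this argument and applying Ramsey's theorem gives (K3).

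By (K1), mutual information is symmetric and satisfies the chain rule. In particular,
\begin{equation}\label{eq:indep}
K(c\mid C,v)\ge I(u;c\mid C,v)\ge I(u;c\mid C)\qquad\text{if }I(u;v\mid C)=0.
\end{equation}

For a bounded point $u\in\R^m$ and $t\in[0,1]$, let $u_t$ be the dyadic cube of side $2^{-\lfloor tn\rfloor}$ containing $u$. We call it \emph{$u$ at precision $t$}. The integer $\lfloor tn\rfloor$ has complexity zero, so we add it to the parameters freely. Directions, lines and hyperplanes are treated in the same way, using finitely many charts.

The function $t\mapsto K(u_t\mid C)$ is nondecreasing, $m$-Lipschitz, and zero at $0$. It is not affected by maps definable over $C$ with bi-Lipschitz constant $2^{o(n)}$. Its value at $t$ is not affected by errors of size $2^{-(t-o(1))n}$, and we say that a relation holds \emph{to precision $t$} if it holds up to such an error. Finally,
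\begin{equation}\label{eq:sep}
K(u_t\mid C)=0\quad\text{if $u,v$ are independent over $C$ and agree to precision $t$.}
\end{equation}

\subsection{Incidences in terms of complexity}
The next two statements correspond to \cite[Proposition 2.3 and Theorem 4.2]{CS}. We give the proofs in our setting.

\begin{lemma}\label{lem:sets}
Suppose that $w>0$ and $K(u_t\mid C)\ge\alpha t$ for $t\le w$. Let $\delta=2^{-\lfloor wn\rfloor}$ and $\eta>0$. Every set $Z\ni u_w$ definable over $C$ has a subset $Z'\ni u_w$, definable over $C$, that is a $(\delta,\alpha,\delta^{-\eta})$-set and has $|Z'|\le\delta^{-\eta}2^{K(u_w\mid C)n}$.
\end{lemma}
\begin{proof}
Take $\eta'\ll\eta w$ and a finite $\eta'$-dense set of precisions $t\in[0,w]$ containing $0$. For each such $t$, choose a relation definable over $C$ that holds for $(u_t,u_w)$ and relates each cube to at most $2^{(K(u_w\mid C,u_t)+\eta')n}$ subcubes. Let $Z'$ consist of the cubes of $Z$ inside $u_0$ that are related to their ancestors at all these precisions. The relation for $t=0$ gives the upper bound on $|Z'|$. Since $u_w\in Z'$, we have $|Z'|\ge2^{(K(u_w\mid C)-\eta')n}$. By (K1), a cube at one of the chosen precisions $t$ therefore contains at most a proportion $2^{(-\alpha t+2\eta')n}$ of $Z'$. The other precisions cost a factor $2^{O(\eta')n}$.
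\end{proof}

\begin{proposition}\label{prop:inc}
Let $m,\kappa,\alpha$ be as in Theorem \ref{thm:RW}. Let $z\in\R^m$ be bounded and lie on a hyperplane $H$ to precision $w$. If $K(z_t\mid C)\ge\alpha t$ and $K(H_t\mid C,z)\ge\kappa t$ for all $t\le w$, then
\[
I(z_w;H_w\mid C)\ge\min\Big\{\alpha,\frac{\alpha+\kappa-(m-2)}2,1\Big\}\,w .
\]
\end{proposition}
\begin{proof}
We may assume that $z\in H$. Fix $\eps>0$, let $\eta$ be given by Theorem \ref{thm:RW}, and put $\delta=2^{-\lfloor wn\rfloor}$. Choose $\mathcal H\ni H_w$, definable over $C$, with at most $2^{(K(H_w\mid C)+\eps)n}$ elements. By Lemma \ref{lem:sets} over $(C,z_w)$, the members of $\mathcal H$ that meet $z_w$ include a $(\delta,\kappa,\delta^{-\eta})$-set of size $\sim M$, where $M\ge2^{(K(H_w\mid C,z_w)-\eps)n}$ is a power of $2$. Note that $K(M)=0$.

The set of cubes met by such a subfamily of $\mathcal H$ is definable over $(C,M)$ and contains $z_w$. By Lemma \ref{lem:sets} it contains a $(\delta,\alpha,\delta^{-\eta})$-set. Apply Theorem \ref{thm:RW} to bound $|\mathcal H|/M$ from below, and let $\eps\to0$.
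\end{proof}

\subsection{Deducing the distance set result}
The rest of the paper is devoted to the following pointwise statement.

\begin{theorem}\label{thm:point}
Let $d\in\{3,4\}$ and $\sigma\in(d/2,d-1)$. Let $x,y\in\R^d$ be bounded with $|x-y|\sim1$, and put $e=\frac{y-x}{|y-x|}$ and $D=|x-y|^2$. Assume that
\begin{itemize}
\item[(i)] $x$ and $y$ are independent;
\item[(ii)] $K(e_t\mid x)\ge\sigma t$ and $K(e_t\mid y)\ge\sigma t$ for all $t\in[0,1]$.
\end{itemize}
Then $K(D_1\mid x)\ge\gamma_d$.
\end{theorem}

To deduce Theorem \ref{thm:main} we need two known results. Peres and Schlag \cite[Section 8]{PS} proved that, for a compact set $F\subset\R^m$ with $\dim_H(F)>1$,
\begin{equation}\label{eq:PS}
\dim_H\{x\in\R^m:\Delta_x(F)\text{ is Lebesgue null}\}\le m+1-\dim_H(F).
\end{equation}
The second result concerns the radial projections $\pi_x(y)=\frac{y-x}{|y-x|}$.

\begin{theorem}[Ren {\cite[Proposition 9.1]{Ren}}]\label{thm:Ren}
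Let $1\le k\le d-1$ be an integer and $s\in(k-1,k]$. Let $\mu,\nu$ be probability measures on $\R^d$ with separated compact supports and finite $s$-energy, which vanish on every $k$-plane. Then, for $\nu$-almost every $x$, we have $\dim_H(\pi_xY)\ge s$ for every Borel set $Y$ with $\mu(Y)>0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $d/2<\sigma<s<\min\{\dim_H(E),d-1\}$ and a probability measure of finite $s$-energy on a compact subset of $E$. If it charges a hyperplane, then $E$ has a compact subset of dimension greater than $d/2$ in that hyperplane, and \eqref{eq:PS} with $m=d-1$ finishes the proof.

Otherwise let $\nu,\mu$ be its normalized restrictions to two separated closed balls of positive measure. By Theorem \ref{thm:Ren}, for $\nu$-almost every $x$ the measure $\pi_x\mu$ has lower local dimension at least $s$ almost everywhere. The same holds with the two measures exchanged. So for $\nu\times\mu$-almost every $(x,y)$ there is a $\Lambda<\infty$ with
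\begin{equation}\label{eq:thin}
\pi_x\mu(B(\pi_xy,\rho))\le\Lambda\rho^\sigma,\qquad \pi_y\nu(B(\pi_yx,\rho))\le\Lambda\rho^\sigma\qquad(\rho>0).
\end{equation}

It suffices to show that, for almost every $(x,y)$, the image of $\mu$ under $|x-\cdot|^2$ has lower local dimension at least $\gamma_d$ at $|x-y|^2$. Suppose not. Then, for some $\gamma<\gamma_d$ and some $\Lambda$, a set of pairs of positive measure satisfies \eqref{eq:thin} and, for infinitely many $n$,
\begin{equation}\label{eq:heavy}
\mu\big\{y':\big||x-y'|^2-|x-y|^2\big|\le2^{-n}\big\}\ge2^{-\gamma n}.
\end{equation}
By the Borel--Cantelli lemma, the set $G_n$ of pairs satisfying \eqref{eq:thin} and \eqref{eq:heavy} has measure at least $n^{-2}$ for infinitely many $n$. Choose the ultrafilter to contain the set of these $n$.

Move $\mu$, $\nu$ and $G_n$ to the grid $2^{-n}\mathbb Z^d$, and round the weights to rationals within a factor $2$. At scales at least $2^{-n}$, this changes only constants in \eqref{eq:thin} and \eqref{eq:heavy}. Put these data in $A$. By saturation, there is a pair $(x,y)\in(G_n)$ that lies in no definable set of product measure at most $2^{-\eps n}$, for any $\eps>0$.

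Let $g$ be a function definable over $x$, and suppose that its fibre through $y$ has $\mu$-measure $2^{-(\beta+o(1))n}$. Then $K(g(y)\mid x)=\beta$. Indeed, the upper bound follows by counting the fibres of about this measure. If the complexity were smaller, then $y$ would lie in a set of exponentially small measure definable over $x$, which by Fubini's theorem contradicts the choice of $(x,y)$. The same argument applies without the condition $x$, and with $x$ and $y$ exchanged.

Taking $g$ to be the identity gives (i), and \eqref{eq:thin} gives (ii). But \eqref{eq:heavy} gives $K(D_1\mid x)\le\gamma$, contradicting Theorem \ref{thm:point}.
\end{proof}

\section{Slicings and projections}\label{sec:proj}

We say that $\theta\in S^{m-1}$ is \emph{generic over $C$} if it belongs to a fixed definable $2^{-n}$-net and $K(\theta\mid C)=m-1$. By saturation, every fixed cap contains such points. The first lemma is Kaufman's transversality argument \cite{Kau}, in the pointwise form used in \cite{LS,CS}.

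\begin{lemma}\label{lem:kauf}
Let $u\in\R^m$ be bounded and let $\theta$ be generic over $(C,u)$. Let $(g,k)$ be one of the following:
\begin{itemize}
\item[(a)] $g=\theta\cdot u$ and $k=1$;
\item[(b)] $g$ is the orthogonal projection of $u$ to $\theta^\perp$, and $k=m-1$;
\item[(c)] $g=\frac{\theta\times u}{|\theta\times u|}$ and $k=1$, where $m=3$, $|u|=1$ and $|\theta\times u|\sim1$.
\end{itemize}
Then, for $w\le1$,
\[
K(g_w\mid C,\theta)\ge\min_{0\le t\le w}\big(K(u_t\mid C)+k(w-t)\big).
\]
\end{lemma}
\begin{proof}
Let $u'$ be an independent copy of $u$ over $(C,\theta,g_w)$, and let $t\le w$ be the largest precision to which $u$ and $u'$ agree. By (K1),
\[
K(\theta,u,u'\mid C)=m-1+2K(u\mid C)-K(g_w\mid C,\theta).
\]
The points $u,u'$ give the same value of $g$ to precision $w$. So, to precision $w-t$, the vector $\theta$ is orthogonal to $u-u'$ in case (a), parallel to $u-u'$ in case (b), and in the span of $u,u'$ in case (c). Hence $K(\theta\mid C,u,u')\le m-1-k(w-t)$. Also $K(u'\mid C,u)\le K(u\mid C)-K(u_t\mid C)$. Comparing these bounds with the displayed identity proves the lemma.
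\end{proof}

We now slice by a generic plane in order to treat small families of planes in $\R^3$. Reductions of this kind appear in \cite{CCLLMS,CS}; see \cite{Nie} for hyperplane Furstenberg estimates beyond the range of \cite{CS}.

\begin{corollary}\label{cor:inc}
Let $m\in\{2,3\}$ and $\kappa\in(0,1]$. Let $z\in\R^m$ be bounded and lie on a hyperplane $H$ to precision $w$. If $K(z_t\mid C)\ge(m-1)t$ and $K(H_t\mid C,z)\ge\kappa t$ for all $t\le w$, then
\[
I(z;H_w\mid C)\ge\frac{1+\kappa}2\,w .
\]
\end{corollary}
\begin{proof}
For $m=2$ this follows from Proposition \ref{prop:inc}. Let $m=3$. Choose $\theta$ generic over $(C,z,H)$, in a cap transversal to the normal of $H$. Put $C'=(C,\theta,(\theta\cdot z)_w)$. Then $C'$ defines a plane $\Pi\perp\theta$ that contains $z$ to precision $w$. By (K1) and Lemma \ref{lem:kauf}(a) over $(C,z_t)$, for $t\le w$ we have
\begin{align*}
K(z_t\mid C')&\ge K(z_t\mid C)+K((\theta\cdot z)_w\mid C,\theta,z_t)-w\\
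&\ge\min_{t\le t'\le w}\big(K(z_{t'}\mid C)-t'\big)\ge t.
\end{align*}
By Lemma \ref{lem:kauf}(c) over $(C,z)$, applied to the normal of $H$, the line $L=H\cap\Pi$ satisfies $K(L_t\mid C',z)\ge\kappa t$. The planar case, applied in $\Pi$, gives $I(z;H_w\mid C')\ge(1+\kappa)w/2$. Finally, $K(H_w\mid C',z)=K(H_w\mid C,z)$ because $\theta$ is generic, so $I(z;H_w\mid C')\le I(z;H_w\mid C)$.
\end{proof}

The last lemma of this section is a version of Orponen's radial projection theorem \cite{Orp}. Like his proof, ours rests on $L^2$ estimates for orthogonal projections.

\begin{lemma}\label{lem:rad}
Let $m\ge2$ and $\alpha>m-1$. Let $u,v\in\R^m$ be bounded and independent over $C$, with $K(u_t\mid C)\ge\alpha t$ and $K(v_t\mid C)\ge(m-1)t$ for $t\le w$. Then the line $L$ through $u$ and $v$ satisfies
\[
I(u;L_t\mid C)\ge(m-1)t\qquad(t\le w).
\]
\end{lemma}
\begin{proof}
Fix $t>0$ and $0<\eta\ll\eps$, and put $\delta=2^{-\lfloor tn\rfloor}$. Let $\mathcal U\ni u_t$ and $\mathcal V\ni v_t$ be given by Lemma \ref{lem:sets}, with exponents $\alpha$ and $m-1$. Let $\varphi,\psi$ be the uniform probability measures on the centres of their cubes, convolved with a smooth bump whose width is a large multiple of $\delta$. The non-concentration conditions give, for $1\le R\le1/\delta$,
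\[
\int_{|\xi|\sim R}|\widehat\varphi|^2\lesssim\delta^{-\eta}R^{m-\alpha},\qquad
\int_{|\xi|\sim R}|\widehat\psi|^2\lesssim\delta^{-\eta}R,
\]
with rapid decay for larger $R$.

Let $T\varphi$ denote the integral of $\varphi$ over a line, as a function on the space of lines. Then $\|T\varphi\|_2^2=c\int|\widehat\varphi(\xi)|^2|\xi|^{-1}d\xi$, and similarly for $\psi$. Thus $\|T\psi\|_2^2\lesssim\delta^{-2\eta}$. Split $\varphi$ at the frequency $R_0=\delta^{-\eps/m}$. The low frequencies contribute $O(R_0^{m-1})=o(\delta^{-\eps})$ to $T\varphi$ at every line. The high frequencies contribute a function of squared norm $O(\delta^{-\eta}R_0^{m-1-\alpha})$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:xray}
\int_{\{T\varphi\gtrsim\delta^{-\eps}\}}T\varphi\cdot T\psi\lesssim\delta^{\beta-2\eta},\qquad\text{where }\beta=\frac{\eps(\alpha-m+1)}{2m}>0.
\end{equation}

Call a pair in $\mathcal U\times\mathcal V$ \emph{heavy} if it lies in a tube of width $O(\delta)$ containing at least a proportion $\delta^{m-1-\eps}$ of $\mathcal U$. The lines within $\delta$ of the axis of this tube have measure $\sim\delta^{2(m-1)}$ and satisfy $T\varphi\gtrsim\delta^{-\eps}$. So each heavy pair contributes $\gtrsim(|\mathcal U||\mathcal V|)^{-1}$ to \eqref{eq:xray}, and the proportion of heavy pairs is $O(\delta^{\beta-2\eta})$.

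For small $\eta$, independence and the size bound in Lemma \ref{lem:sets} now show that $(u_t,v_t)$ is not heavy. Hence
\[
K(u_t\mid C,L_t)\le K(u_t\mid C)+\eta-(m-1-\eps)t.
\]
Let $\eta$ and $\eps$ tend to $0$.
\end{proof}

\section{Incidence bounds for bisectors}\label{sec:bis}

Throughout this section $x,y$ satisfy the assumptions of Theorem \ref{thm:point}. In particular $K(x_t)\ge\sigma t$ and $K(y_t)\ge\sigma t$.

\subsection{The second pin}
Fix $0\le a<R\le1$ such that, for some $\alpha\in(d-2,d-1]$,
\begin{equation}\label{eq:base}
K(x_t\mid x_a)\ge\alpha(t-a)\qquad(a\le t\le R).
\end{equation}
Let $x'$ be an independent copy of $x$ over $(y,x_a)$. Put
\[
X=(x,x'),\qquad D'=|x'-y|^2,\qquad w=1-a.
\]
Let $\ell$ be the line through $x$ and $x'$, and let $z$ be its direction. Let $\omega$ be the unit vector orthogonal to $\ell$ that points from $\ell$ towards $y$. Given $X$, it ranges over a sphere of dimension $d-2$. The construction is symmetric in $x$ and $x'$, so all results of this section also hold with the pins exchanged.

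\begin{lemma}\label{lem:pin}
The point $y$ is independent of $X$. We have $|x-x'|=2^{-(a+o(1))n}$ and $\operatorname{dist}(y,\ell)=2^{-o(n)}$. Moreover, for $t\le R-a$,
\[
K(z_t\mid x)\ge(d-2)t,\qquad K(\omega_t\mid X)=(d-2)t.
\]
\end{lemma}
\begin{proof}
We have $K(x'\mid x,y)=K(x\mid x_a,y)=K(x\mid x_a)\ge K(x'\mid x)$. So $y$ is independent of $X$, and $x,x'$ are independent over $x_a$. The estimate for $|x-x'|$ follows from \eqref{eq:sep} and \eqref{eq:base}.

Rescale $x_a$ to the unit cube, and project along a direction $\theta$ that is generic over $X$. The images $u,u'\in\R^{d-1}$ of $x,x'$ are independent over $C=(x_a,\theta)$. By Lemma \ref{lem:kauf}(b), they have complexity at least $\alpha t$ over $C$ at each precision $t\le R-a$. By Lemma \ref{lem:rad} and \eqref{eq:indep}, the line $L$ through them has $K(L_t\mid x,\theta)\ge(d-2)t$. Since $|u-u'|=2^{-o(n)}$, this line is determined to precision $t$ by $x,\theta$ and $z_t$. This proves the bound for $z$.

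Now regard $e$ and $z$ as points in an affine chart of the projective space of dimension $d-1$. They are independent over $x$. By \eqref{eq:sep} their distance is $2^{-o(n)}$, and hence so is $\operatorname{dist}(y,\ell)$. Since $\sigma>d/2\ge d-2$, Lemma \ref{lem:rad} applies to $e$ and $z$ over $x$. Given $X$, the projective line through them is determined by $\omega$. So \eqref{eq:indep} gives $K(\omega_t\mid X)\ge(d-2)t$, and the opposite inequality is trivial.
\end{proof}

The difference $D-D'$ is an affine function of $y$ with gradient $2(x'-x)$. Therefore $(X,D_1,D'_1)$ determines, to precision $w$, the projection of $y$ to $\ell$ and the distance from $y$ to $\ell$. It thus confines $y$, to precision $w$, to a $(d-2)$-sphere around $\ell$, on which $\omega$ is a coordinate. Define
\[
\tilde s(t)=K(y_t\mid X,D_1,D_1')\qquad(0\le t\le w).
\]
This function is nondecreasing and $(d-2)$-Lipschitz.

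\begin{definition}
A number $b\in[0,w)$ is a \emph{branching point} if $\tilde s(t)>\tilde s(b)$ for all $t\in(b,w]$. It is \emph{steep} if $\tilde s(t)-\tilde s(b)>t-b$ for all $t>b$ close enough to $b$.
\end{definition}

If $\tilde s$ first attains its maximum at $c>0$, then there are branching points increasing to $c$. Indeed, the last point at which $\tilde s$ takes any given smaller value is a branching point.

\subsection{The complexity of a bisector}
Let $b\ge1-R$ be a branching point, so that $w-b\le R-a$. Let $y^0,y^1,y^2,y^3$ be copies of $y$ over
\[
C_b=(X,D_1,D_1',y_b),
\]
chosen as in (K3). Let $\omega^i$ be the corresponding unit vectors, and put $v^{ij}=\frac{y^i-y^j}{|y^i-y^j|}$. By \eqref{eq:sep},
\begin{equation}\label{eq:apart}
|y^i-y^j|=2^{-(b+o(1))n}\qquad(i\ne j).
\end{equation}
All four points lie on the same sphere around $\ell$ to precision $w$. Hence
\begin{equation}\label{eq:chord}
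v^{ij}=\frac{\omega^i-\omega^j}{|\omega^i-\omega^j|}\quad\text{and}\quad v^{ij}\cdot z=0\qquad\text{to precision }w-b.
\end{equation}
By (K3), the function $h(t)=K(v^{ij}_t\mid X)$ does not depend on the pair $i\neq j$.

\begin{lemma}\label{lem:chords}
Let $t\le w-b$. If $t\le b$, then $h(t)\ge t$. If $t\ge b$, then
\begin{equation}\label{eq:three}
h(t)\ge b+\tfrac13(t-b)+\tfrac23\big(\tilde s(t)-\tilde s(b)\big).
\end{equation}
If $t\ge b$, $d=4$ and $b$ is steep, then
\begin{equation}\label{eq:four}
h(t)\ge b+\tfrac12(t-b)+\tfrac34\big(\tilde s(t)-\tilde s(b)\big).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:apart} and \eqref{eq:chord}, for $t\le\min\{b,w-b\}$ the vector $\omega^0$ is orthogonal to $v^{01}$ to precision $t$. Hence $K(\omega^0_t\mid X,v_t^{01})\le(d-3)t$, and Lemma \ref{lem:pin} gives $I(v^{01}_t;\omega^0_t\mid X)\ge t$. This proves the first claim. It also shows that, for $b\le t\le w-b$,
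\begin{equation}\label{eq:hprime}
h(t)\ge b+h'(t),\qquad\text{where }h'(t)=K(v^{01}_t\mid X,\omega^0_b).
\end{equation}
The vectors $\omega^i$ agree to precision $b$, so every $v^{ij}_t$ has complexity $h'(t)$ over $(X,\omega_b^0)$.

Let $k\in\{3,4\}$, and let $V$ be the list of the directions of the sides of the polygon $y^0\cdots y^{k-1}$, at precision $t$. Then
\begin{equation}\label{eq:polygon}
k\,h'(t)\ge K(V\mid X,\omega^0_b)\ge I(V;\omega^0_t\mid X,\omega_b^0)+K(V\mid X,y^0).
\end{equation}
Let $\rho_{ij}$ be the linear reflection of $z^\perp$ with normal $\omega^i-\omega^j$. It exchanges $\omega^i$ and $\omega^j$. For each side of the polygon, \eqref{eq:chord} shows that $(X,V)$ determines $\rho_{ij}$ to precision $t$. So $(X,V,y^0)$ determines all the vertices to precision $t$. Since $C_b$ is definable over $(X,y^0)$, and the vertices are independent over $C_b$, we get
\begin{equation}\label{eq:fibre}
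K(V\mid X,y^0)\ge(k-1)\big(\tilde s(t)-\tilde s(b)\big).
\end{equation}

\emph{Triangles.} The sides of the triangle $\omega^0\omega^1\omega^2$ span a two-dimensional subspace. The product $\rho'=\rho_{20}\rho_{12}\rho_{01}$ has determinant $-1$ on this subspace and is the identity on its orthogonal complement. So $\rho'$ is a reflection. It fixes $\omega^0$, and $(X,V)$ determines its mirror to precision $t$. Therefore $K(\omega^0_t\mid X,\omega_b^0,V)\le(d-3)(t-b)$. By Lemma \ref{lem:pin}, the mutual information in \eqref{eq:polygon} is at least $t-b$. Together with \eqref{eq:hprime} and \eqref{eq:fibre}, this proves \eqref{eq:three}.

\emph{Quadrilaterals.} Let $d=4$, so that the $\omega^i$ lie on a $2$-sphere, and let $b$ be steep. The normal of $\rho'$ is parallel to the plane of $\omega^0\omega^1\omega^2$ and orthogonal to $\omega^0$. It is thus the tangent at $\omega^0$ to the circle $\Gamma'$ through these three points. Likewise, $\rho''=\rho_{30}\rho_{23}\rho_{02}$ is the reflection whose normal is the tangent at $\omega^0$ to the circle $\Gamma''$ through $\omega^0,\omega^2,\omega^3$. Let $\phi\in[0,\pi/2]$ be the angle between these tangents.

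We claim that $\phi=2^{-o(n)}$. Suppose that $\phi\le2^{-\eta n}$ for some small $\eta>0$, and invert about $\omega^0$. The circles become two lines meeting at angle $\phi$ at the image of $\omega^2$. By \eqref{eq:apart}, the images of $\omega^2$ and $\omega^3$ are at distance $2^{(b+o(1))n}$ from $\omega^0$. So the image of $\omega^3$ is within $2^{(b-\eta+o(1))n}$ of the image of $\Gamma'$. Inverting back, we find that $\omega^3$ lies on $\Gamma'$ to precision $b+\eta$. For $b<t'\le\min\{b+\eta,w\}$ this gives
\[
\tilde s(t')-\tilde s(b)=K(y^3_{t'}\mid C_b,y^0,y^1,y^2)\le t'-b,
\]
which contradicts steepness and proves the claim.

Now $\rho_{30}\rho_{23}\rho_{12}\rho_{01}=\rho''\rho'$ is a rotation through the angle $2\phi$ about $\omega^0$. The pair $(X,V)$ determines this rotation to precision $t$. By the claim, it also determines its axis to precision $t$. So the mutual information in \eqref{eq:polygon} equals $2(t-b)$, and \eqref{eq:four} follows.
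\end{proof}

\subsection{From bisectors to distances}
For $b\le w$, define
\[
q(b)=K(D_1'\mid X,D_1,y_b).
\]
This is at most $w-b$. The next proposition bounds the difference.

\begin{proposition}\label{prop:q}
Let $b\ge1-R$ be a branching point.
\begin{itemize}
\item[(i)] We have $w-b-q(b)\le\frac13(w-2b)_+$.
\item[(ii)] Let $d=4$. Suppose that, for some $c\in(b,w/2]$, we have $\tilde s(t)-\tilde s(b)>t-b$ on $(b,c]$, and that $\tilde s$ is constant on $[c,w]$. Then
\[
w-b-q(b)\le\Big(\tfrac14(w-2b)-\tfrac38\big(\tilde s(w)-\tilde s(b)\big)\Big)_+.
\]
\end{itemize}
\end{proposition}
\begin{proof}
Since $x'$ is independent of $y$ over $x$,
\begin{align*}
K(y^1\mid X,y^0)&=K(y\mid C_b)=K(y\mid x,D_1,y_b)-q(b),\\
K(y^1\mid x,y^0)&\le K(y\mid x,D_1,y_b).
\end{align*}
Subtracting, and using $I(x';y^0\mid x)=0$, we obtain
\begin{equation}\label{eq:info}
q(b)\ge I(x';y^0,y^1\mid x)\ge I(z;v^{01}\mid x).
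\end{equation}
In an affine chart of the projective space of dimension $d-1$, the point $z$ lies on the hyperplane $(v^{01})^\perp$ to precision $w-b$, by \eqref{eq:chord}. Suppose that $\kappa\in(0,1]$ and $h(t)\ge\kappa t$ for all $t\le w-b$. Then Lemma \ref{lem:pin} allows us to apply Corollary \ref{cor:inc} over $x$, and \eqref{eq:info} gives
\begin{equation}\label{eq:kappa}
w-b-q(b)\le\tfrac12(1-\kappa)(w-b).
\end{equation}

By Lemma \ref{lem:chords}, $h(t)\ge\min\{t,(t+2b)/3\}$. This lower bound is concave and vanishes at $0$, so we may take $\kappa(w-b)=\min\{w-b,(w+b)/3\}$. Then \eqref{eq:kappa} is (i).

In (ii) the point $b$ is steep. Put $S=\tilde s(w)-\tilde s(b)$. Lemma \ref{lem:chords} gives $h(t)\ge t$ for $t\le c$, and $h(t)\ge\frac12(t+b)+\frac34S$ for $t\ge c$. So we may take $\kappa(w-b)=\min\{w-b,\frac12w+\frac34S\}$, and \eqref{eq:kappa} gives (ii).
\end{proof}

\section{Selecting scales for Lipschitz functions}\label{sec:lip}

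This section is about real functions only. We use the constants
\[
(k,\beta)=(1,\tfrac25)\ \text{ if }d=3,\qquad (k,\beta)=(2,\tfrac34)\ \text{ if }d=4.
\]
In the application, $f$ is the complexity function of $y$, and $kt-\Delta(t)$ is the joint complexity of its distances to $k$ pins. The function $s$ is the complexity of $y$ that remains once these distances are known. The first lemma finds a scale at which a large value of $\Delta$ cannot be accounted for by smaller scales.

\begin{lemma}\label{lem:extremal}
Let $f,\Delta$ be continuous on $[0,1]$ and vanish at $0$. Suppose that $f(t)\ge dt/2$, that $\Delta$ is nondecreasing, and that $\Delta(1)>k(1-\gamma_d)$. Then there is an $r\in(0,1]$ such that the following holds after $f(t),\Delta(t)$ are replaced by $f(rt)/r,\Delta(rt)/r$.

Let $s$ be continuous with $s(0)=0$ and $s(t)\le f(t)-kt+\Delta(t)$, with equality at $t=1$. Put
\begin{equation}\label{eq:notation}
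\lambda(t)=\Delta(1)-\Delta(t),\quad S(t)=s(1)-s(t),\quad U(t)=\frac{1-t}2-\beta S(t).
\end{equation}
Then
\begin{equation}\label{eq:V}
\lambda(t)>\Big(\min_{0\le u\le t}U(u)\Big)_+\qquad(0\le t<1).
\end{equation}
Moreover, $s(1)>5/7$ if $d=3$, and $s(1)>2/7$ if $d=4$.
\end{lemma}
\begin{proof}
Let $\psi(u)=u/2-\beta(f(u)-ku)$ and $\Psi(t)=\max_{u\le t}\psi(u)$. In both dimensions,
\[
\Psi(1)\le\tfrac12-\beta(\tfrac d2-k)=(1+\beta)k(1-\gamma_d)<(1+\beta)\Delta(1).
\]
So, for small $\eps>0$, the function $(1+\beta)\Delta(t)-\Psi(t)-\eps t$ has a positive maximum, attained at some $r>0$. After rescaling we have $r=1$, and
\[
(1+\beta)\lambda(t)>\Psi(1)-\Psi(t)\ge0\qquad(t<1).
\]
Choose $u\le t$ with $\Psi(t)=\psi(u)$. The assumption on $s$ gives
\[
f(1)-f(u)-k(1-u)\le S(u)-\lambda(u)\le S(u)-\lambda(t).
\]
Hence $\Psi(1)-\Psi(t)\ge\psi(1)-\psi(u)\ge U(u)+\beta\lambda(t)$, which proves \eqref{eq:V}.

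Finally, \eqref{eq:V} at $t=0$ says that $\Delta(1)>\frac12-\beta s(1)$, while $s(1)\ge\frac d2-k+\Delta(1)$. Combining these gives the bounds on $s(1)$.
\end{proof}

The second lemma is needed only for $d=3$. It selects the precision at which we will localize $y$. The precision $w$ in its statement will be dictated by the pin, so we have to allow for a whole range of values.

\begin{lemma}\label{lem:select}
Let $s$ be nondecreasing and $2$-Lipschitz on $[0,1]$, with $s(0)=0$ and $s(1)>5/7$. Define $S,U$ by \eqref{eq:notation} with $\beta=2/5$, and let $m=(\min_{[0,1/2]}U)_+$. Suppose that
\begin{equation}\label{eq:top}
S(t)\le\Big(\frac{1-t}2-m\Big)_+\qquad(1/2\le t\le1).
\end{equation}
Then there is a $b\in[0,1/2]$ such that, for every $w\in(b,\frac{3+b}4]$, the number $N=w-b-(s(w)-s(b))$ satisfies
\begin{equation}\label{eq:N}
N\le\min\Big\{m,\frac{w-b}2\Big\}\qquad\text{and}\qquad 2N\le5m+2b-w.
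\end{equation}
\end{lemma}
\begin{proof}
Note that $m\le U(0)_+<3/14$. We first find $b\le1/2$ such that, with $J=(\frac{1-b}8-m)_+$,
\begin{itemize}
\item[(a)] $s(t)-s(b)\ge t-b$ on $[b,1/2]$;
\item[(b)] $S(b)\ge m$;
\item[(c)] $S(b)\ge\frac34(1-b)-m+J$;
\item[(d)] $S(b)\ge\frac98-\frac{13}8b-\frac52m+J$.
\end{itemize}

If $m\le1/6$, let $b$ minimize $U$ on $[0,1/2]$. Equivalently, $b$ minimizes $s(t)-\frac54t$, which gives (a). Since $U(b)\le m$, we have $S(b)\ge\frac54(1-b)-\frac52m$. This is at least $\frac5{24}$, which gives (b). It gives (d) because $J\le\frac{1-b}8$. It gives (c) because $\frac12(1-b)\ge\frac32m$ when $J=0$, and $\frac38(1-b)\ge\frac12m$ when $J>0$.

If $m>1/6$, let $b$ minimize $s(t)-t$ on $[0,1/2]$. Then (a) holds, $J=0$, and $S(b)\ge\frac57-b\ge\frac3{14}$, which gives (b). Both (c) and (d) follow from $\frac57>\frac{17}{24}=\frac78-\frac16=\frac98-\frac5{12}$.

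We now check \eqref{eq:N}, using $N=w-b-S(b)+S(w)$. Suppose that $w\le1/2$. Then $N\le0$ by (a). By \eqref{eq:top} and the Lipschitz bound, $S(w)\le\frac54-2w-m$. By (d), $S(b)\ge\frac54-\frac74b-\frac72m$. Hence $2N\le5m+\frac32b-2w$, which is enough.

Suppose that $w\ge1/2$. Then
\begin{equation}\label{eq:Nbound}
N\le w-b-S(b)+\Big(\frac{1-w}2-m\Big)_+.
\end{equation}
The right side increases with $w$, so $N\le\frac34(1-b)-S(b)+J$. By (c) this gives $N\le m$. By (d) it gives $2N\le5m+\frac74b-\frac34\le5m+2b-w$. It remains to show that $N\le\frac{w-b}2$ when $\frac{w-b}2<m$. In that case \eqref{eq:Nbound}, (b) and (c) give
\[
N-\frac{w-b}2\le\max\Big\{\frac{w-b}2,\frac{1-b}2-m\Big\}-S(b)\le0.\qedhere
\]
\end{proof}

\section{The complexity of distances}\label{sec:dist}

We now prove Theorem \ref{thm:point}. Put
\[
f(t)=K(y_t),\qquad p(t)=K(D_t\mid x).
\]
Replacing $n$ by $\lfloor rn\rfloor$ preserves independence and the assumptions of the theorem, and it rescales all complexity functions as in Lemma \ref{lem:extremal}. We may therefore carry out the rescaling of that lemma whenever we apply it.

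\subsection{Dimension four}
\begin{proof}[Proof of Theorem \ref{thm:point} for $d=4$]
Since $\sigma>2$, we can choose $x'$ as in Section \ref{sec:bis} with $a=0$ and $R=w=1$. Let
\[
\Delta(t)=2t-K(D_t,D'_t\mid X).
\]
This function is nondecreasing. Since $x'$ is a copy of $x$ over $y$, we have $2p(1)\ge2-\Delta(1)$. So it suffices to show that $\Delta(1)\le2/7$.

Suppose not, and rescale as in Lemma \ref{lem:extremal}. After rescaling we may take $s=\tilde s$ in that lemma, because
\[
\tilde s(t)\le K(y_t\mid X,D_t,D_t')=f(t)-2t+\Delta(t),
\]
with equality at $t=1$. Let $q'$ be defined like $q$, with the pins exchanged. Since $(X,y_b)$ determines both distances to precision $b$,
\begin{equation}\label{eq:two}
\lambda(b)\le2(1-b)-K(D_1,D_1'\mid X,y_b)\le2(1-b)-q(b)-q'(b).
\end{equation}
Proposition \ref{prop:q} applies to both $q$ and $q'$.

Let $c>0$ be the first point with $s(c)=s(1)$. If $c>1/2$, there is a branching point $b\in(1/2,1)$. Then $\lambda(b)\le0$ by \eqref{eq:two} and Proposition \ref{prop:q}(i), contradicting \eqref{eq:V}. So $c\le1/2$.

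Let $b$ be the largest minimizer of $s(t)-t$ on $[0,c]$. For $u\le b$ we have $S(u)\le S(b)+b-u$. Hence \eqref{eq:V} gives
\begin{equation}\label{eq:lower4}
\lambda(b)>\big(\tfrac12-\tfrac34b-\tfrac34S(b)\big)_+.
\end{equation}
If $b<c$, then Proposition \ref{prop:q}(ii) and \eqref{eq:two} give $\lambda(b)\le(\frac12-b-\frac34S(b))_+$, contradicting \eqref{eq:lower4}.

If $b=c$, then $S(b)=0$ and $b\ge s(b)=s(1)>2/7$. Apply Proposition \ref{prop:q}(i) and \eqref{eq:two} at branching points increasing to $b$. In the limit,
\[
\lambda(b)\le\tfrac23(1-2b)\le\tfrac12-\tfrac34b,
\]
where the last inequality is equivalent to $b\ge2/7$. This again contradicts \eqref{eq:lower4}.
\end{proof}

\subsection{Dimension three}
Let $d=3$. In this subsection we put
\[
\Delta(t)=t-p(t),\qquad s(t)=K(y_t\mid x,D_1),
\]
and we use the notation \eqref{eq:notation}. Both functions are nondecreasing. The function $s$ is $2$-Lipschitz, since $(x,D_1)$ confines $y$ to a sphere to precision $1$. Also $s(t)\le K(y_t\mid x,D_t)=f(t)-t+\Delta(t)$, with equality at $t=1$.

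We need two upper bounds for $\lambda$. The first is the linearization used in \cite{CS}, expressed in terms of $s$.

\begin{lemma}\label{lem:linear}
Let $1/2\le b<1$ and $\tau>0$. If $s(t)-s(b)\ge\tau(t-b)$ on $[b,1]$, then $\lambda(b)\le(\frac12-\tau)_+(1-b)$.
\end{lemma}
\begin{proof}
For $t\in[b,1]$ we have
\begin{equation}\label{eq:split}
\begin{split}
f(t)-f(b)&=s(t)-s(b)+I(y_t;D_1\mid x,y_b)\\
&\ge\tau(t-b)+K(D_t\mid x,y_b).
\end{split}
\end{equation}
Let $\alpha\in[\tau,3]$ be the infimum of $\frac{f(t)-f(b)}{t-b}$ over $t\in(b,1]$, and put $\varrho=\min\{\alpha,\frac\alpha2+\frac14,1\}$.

Rescale $y_b$ to the unit cube, and let $H$ be the image of the plane through $y$ with normal $e$. Since $t\le2b$, the data $(x,y_b,D_t)$ determine $H$ to precision $t-b$. Also $K(H_u\mid y)\ge3u/2$ for all $u\le1-b$, by assumption (ii) of Theorem \ref{thm:point}. Independence and Proposition \ref{prop:inc}, with $m=3$ and $\kappa=3/2$, give
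\[
K(D_t\mid x,y_b)=I(y;x,D_t\mid y_b)\ge I(y;H_{t-b}\mid y_b)\ge\varrho(t-b).
\]
By \eqref{eq:split}, $\alpha\ge\tau+\varrho$. In view of the definition of $\varrho$, this forces $\varrho\ge\min\{\frac12+\tau,1\}$. The lemma follows, since $p(1)-p(b)\ge K(D_1\mid x,y_b)\ge\varrho(1-b)$.
\end{proof}

The second bound uses a nearby pin.

\begin{lemma}\label{lem:near}
For every $b\in[0,1)$ there are $w\in(b,\frac{3+b}4]$ and $c\in[b,w]$ with the following properties, where $N=w-b-(s(w)-s(b))$.
\begin{itemize}
\item[(i)] $\lambda(1-w+b)\le N+c-b$.
\item[(ii)] If $c>b$, then $\lambda(1-w+c')\le\frac13(w-2c')_+$ for a sequence of numbers $c'<c$ increasing to $c$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $R=1-b$. Since $\sigma>3/2$, there is an $\alpha\in(1,2)$ with
\[
K(x_R)-K(x_{R/4})\ge(\sigma-\tfrac34)R>\alpha\cdot\tfrac34R.
\]
Let $a$ minimize $K(x_t)-\alpha t$ on $[R/4,R]$. Then $a<R$ and \eqref{eq:base} holds. Choose $x'$ as in Section \ref{sec:bis}. The number $w=1-a$ lies in $(b,\frac{3+b}4]$.

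For $t\le w$, the pair $(X,y_t)$ determines $D-D'$ to precision $a+t$. So $(X,D_1,y_t)$ determines $D'$ to that precision. Since $K(D'_u\mid X)=p(u)$ for all $u$, we get
\[
q(t)\le K(D_1'\mid X,D'_{a+t})=p(1)-p(a+t),
\]
that is,
\begin{equation}\label{eq:shift}
\lambda(1-w+t)\le w-t-q(t).
\end{equation}

Let $c$ be the first point of $[b,w]$ with $\tilde s(c)=\tilde s(w)$. Since $\tilde s$ is $1$-Lipschitz,
\begin{align*}
q(b)&\ge I(y_w;D_1'\mid X,D_1,y_b)=\big(s(w)-s(b)\big)-\big(\tilde s(w)-\tilde s(b)\big)\\
&\ge s(w)-s(b)-(c-b).
\end{align*}
With \eqref{eq:shift}, this proves (i). If $c>b$, there are branching points $c'>b=1-R$ increasing to $c$. For these, (ii) follows from \eqref{eq:shift} and Proposition \ref{prop:q}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:point} for $d=3$]
Suppose that $\Delta(1)>3/14$, and rescale as in Lemma \ref{lem:extremal}. Write $m(t)$ for the right side of \eqref{eq:V}, and put $m=m(1/2)$.

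We first verify \eqref{eq:top}. Let $t\in[1/2,1)$ with $S(t)>0$, and put
\[
\tau^*=\sup_{t\le u<1}\frac{S(u)}{1-u}.
\]
Take $\tau\in(\frac25\tau^*,\tau^*)$, and let $b$ minimize $s(u)-\tau u$ on $[t,1]$. Then $b<1$. By \eqref{eq:V} and Lemma \ref{lem:linear}, we have $\tau<1/2$ and
\[
m(b)<\lambda(b)\le(\tfrac12-\tau)(1-b).
\]
For $u\in[t,b]$ we have $U(u)\ge(\frac12-\frac25\tau^*)(1-u)\ge(\frac12-\tau)(1-b)>m(b)$. Therefore $m(t)=m(b)<(\frac12-\tau)(1-t)$. Letting $\tau\to\tau^*$, we obtain
\[
m(t)\le\frac{1-t}2-S(t)<U(t).
\]
Thus $m(t)$ cannot decrease on the interval of those $t\ge1/2$ for which $S(t)>0$. So it equals $m$ there, and \eqref{eq:top} follows. At the remaining points $t\ge1/2$ we have $U(t)=(1-t)/2$. Hence \eqref{eq:V} gives
\begin{equation}\label{eq:V3}
\lambda(t)>\min\Big\{m,\frac{1-t}2\Big\}\qquad(0\le t<1).
\end{equation}

Now take $b$ from Lemma \ref{lem:select}, and then $w,c$ from Lemma \ref{lem:near}. If $c=b$, then Lemma \ref{lem:near}(i) and \eqref{eq:N} contradict \eqref{eq:V3} at $t=1-w+b$. If $c>\max\{b,w/2\}$, then Lemma \ref{lem:near}(ii) gives a point $t<1$ with $\lambda(t)\le0$, which also contradicts \eqref{eq:V3}.

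There remains the case $b<c\le w/2$. By Lemma \ref{lem:near}(ii) and continuity,
\[
\lambda(1-w+c)\le\frac{w-2c}3\le\frac{w-c}2 .
\]
So \eqref{eq:V3} forces $3m<w-2c$. In particular $m\le(w-b)/2$. Applying \eqref{eq:V3} at $1-w+b$, then Lemma \ref{lem:near}(i), and then \eqref{eq:N}, we conclude that
\[
m<N+c-b<\frac{5m+2b-w}2+\frac{w-3m}2-b=m.
\]
This contradiction completes the proof of Theorem \ref{thm:point}, and hence of Theorem \ref{thm:main}.
\end{proof}

\end{document}
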